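\documentclass[10pt]{amsart}

\usepackage{amssymb, amsmath, amsthm}

\def\zz{{\bf Z}}
\def\ff{{\bf F}}
\def\calc{\mathcal{C}}
\def\cals{\mathcal{S}}
\def\calh{\mathcal{H}}
\def\calp{\mathcal{P}}
\def\lk{\operatorname{lk}}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}
\title[Knots with prescribed $\tau$ and $s$]{Topologically slice knots with prescribed Ozsv\'ath-Szab\'o and Rasmussen invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Livingston found a knot with Alexander polynomial one on which the concordance invariants $\tau$ and $s/2$ disagree. There is a Rasmussen invariant $s_p$ in each characteristic $p$, and only finitely many of these have been known to be independent. This paper determines the simultaneous values of $\tau$ and all the $s_p$ on Alexander polynomial one knots of each genus: the only restrictions are the genus bound and the equality $s_p=s_0$ for almost all $p$. In particular, the Rasmussen invariants of all characteristics are linearly independent. It follows that the smooth concordance group of topologically slice knots has a $\zz^\infty$ summand generated by genus one knots that are $\nu^+$-equivalent to the unknot.
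\end{abstract}
\maketitle

The invariants $\tau$ of Ozsv\'ath and Szab\'o~\cite{os} and $s$ of Rasmussen~\cite{ra} are homomorphisms on the smooth concordance group $\calc$, and both $|\tau|$ and $|s|/2$ bound the 4-genus from below. Hedden and Ording~\cite{ho} showed that $\tau\ne s/2$. Livingston~\cite{liv} altered their examples to separate the two invariants on a knot with Alexander polynomial one, which is topologically slice by~\cite{fr}. Together with the invariant $\delta$ of Manolescu and Owens~\cite{mo}, this gave a $\zz^3$ summand of the group $\cals\subset\calc$ of topologically slice knots. Summands of infinite rank were later found using knot Floer homology~\cite{hom, dhst}, including one generated by polynomial one knots~\cite{kp}.

Rasmussen's construction works over any field~\cite{mtv, ls}, giving an invariant $s_p$ for each $p$ in the set $\calp=\{0,2,3,5,\dots\}$ of characteristics. Seed found that $s_2\ne s_0$ (see~\cite{ls}), and Lewark and Zibrowius~\cite{lz} showed that $s_0,s_2,s_3$ are linearly independent; see also Sch\"utz~\cite{sc}. These results rest on computer calculations, one prime at a time. The $s_p$ are independent on a group of abstract chain complexes (see~\cite{lip}), but for knots it appears to have been open whether infinitely many of them are distinct. The strongest earlier form of Livingston's theorem for $\tau$ and $s$ is in~\cite[Section 2.2]{lz}: the pair $(\tau,s_2/2)$ takes every value allowed by the genus bound on polynomial one knots. Here all the characteristics are prescribed at once.

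\begin{maintheorem}\label{main}
Let $g\ge 0$, $c_\tau$, and $c_p$ for $p\in\calp$ be integers. There is a knot $K$ with Alexander polynomial one and Seifert genus $g$ such that
\[ \tau(K)=c_\tau \quad\text{and}\quad s_p(K)=2c_p \ \text{ for all } p\in\calp \]
if and only if $|c_\tau|\le g$, $|c_p|\le g$ for all $p$, and $c_p=c_0$ for all but finitely many $p$.
\end{maintheorem}

These conditions hold for every knot, even with $g$ taken to be the 4-genus. Thus no further values occur if the condition on the Alexander polynomial is dropped.

\begin{maincorollary}\label{cor}
The invariants $\tau,s_0,s_2,s_3,s_5,\dots$ are linearly independent on polynomial one knots. For each prime $p$ there is a polynomial one knot $K_p$ of genus one with $s_p(K_p)=2$, on which $\tau$ and all other Rasmussen invariants vanish. The $K_p$ form a basis of a $\zz^\infty$ summand of $\calc$ contained in $\cals$, and every knot in this summand is $\nu^+$-equivalent to the unknot.
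\end{maincorollary}

In particular, the Floer invariants used in~\cite{hom,dhst,kp} vanish on this summand.

The proof uses no machine computation. Each band of a Seifert surface determines a class in homological degree $-1$, and these classes obstruct a jump in $s_p$ when a band is twisted. Twisting the surface along a circle produces a linear functional on these classes. Its values are linking numbers, read in the coefficient field, and this is where the characteristic enters. The treatment of full twists draws on Rozansky~\cite{ro}, Manolescu, Marengon, Sarkar and Willis~\cite{mmsw}, and Ren~\cite{re}. The last step, tying knots into both bands of a genus one surface and applying a theorem of Levine~\cite{le}, follows the approach of~\cite{lz}.

\section{Extremal surfaces.}

Fix a field $\ff$ of characteristic $p$ and write $s=s_p$. Let $R=\ff[H]$ and $V=R[X]/(X^2-HX)$, where $H$ has quantum degree $-2$ and the basis elements $1,X$ have degrees $1,-1$. For an oriented link diagram $D$, let $C(D)$ be the associated Bar-Natan complex~\cite{bn}, with homology $\calh^{i,l}$ in homological degree $i$ and quantum degree $l$. The quotient $C(D)/H$ is the Khovanov complex. For a tangle $T$, let $[T]$ be its complex of flat tangles and dotted cobordisms over $R$.

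Shade $D$ in checkerboard fashion. For a point $z$ of $D$, let $x_z$ be multiplication at $z$ by $X$ if the region to the left of $z$ is shaded, and by $H-X$ if it is not. The following facts are standard~\cite{ra,mtv,bw,bs,al}.

\begin{enumerate}
\item[(a)] A path along $D$ from $z$ to $z'$ gives a homotopy $h$ with $dh+hd=x_{z'}-x_z$. It is a sum of local terms, one for each passage through a crossing.
\item[(b)] After $H$ is inverted, the homology is free, with a basis indexed by the orientations of the link. Each $x_z$ acts on each basis element as $0$ or $H$. There is exactly one basis element on which all $x_z$ act as $H$; call its span the {\it principal line}. The projection onto this line is $\prod x_z/H$, taken over any finite set of points meeting every component. Call a class {\it pure} if it becomes a nonzero element of the principal line.
\item[(c)] The largest quantum degree of a homogeneous pure class of a link $L$ is $s(L)-1$. Also, $s(L\sqcup L')=s(L)+s(L')-1$.
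\item[(d)] An oriented band move induces a chain map of quantum degree $-1$ that commutes with the $x_z$ and takes pure classes to pure classes. It changes $s$ by at most one.
\item[(e)] The substitution $H\mapsto -H$, $X\mapsto X-H$ commutes with multiplication and comultiplication. It defines an $\ff$-linear automorphism $y\mapsto\bar y$ of $C(D)$ that preserves both degrees and is the identity modulo $H$. It carries the principal line to the line on which all $x_z$ vanish.
\end{enumerate}

Let $\Sigma\subset S^3$ be an oriented surface formed from a disk by adding bands. By (d), $s(\partial\Sigma)\ge\chi(\Sigma)-1$. Call $\Sigma$ {\it extremal} if equality holds. By (d) again, cutting a band of an extremal surface leaves an extremal surface.

Suppose that a circle $O$ bounds a disk meeting $\Sigma$ in cocores of bands. A {\it right twist along $O$} is a full right-handed twist of everything passing through that disk. It raises the framing of a curve $\gamma\subset\Sigma$ by $\lk(\gamma,O)^2$. A {\it left twist} is its inverse. Let $A(J,t)$ be the annulus with core $J$ and framing $t$, and let $U$ be the unknot. The annuli $A(U,0)$ and $A(U,1)$, bounded by the unlink and the negative Hopf link, are extremal.

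\begin{lemma}\label{tie}
Suppose $A(J,t)$ is extremal, and $\Sigma'$ is obtained from $\Sigma$ by tying $J$ into a band with framing $t$. Then $s(\partial\Sigma')\le s(\partial\Sigma)$.
\end{lemma}

\begin{proof}
Two band moves turn $\partial\Sigma'$ into $\partial\Sigma\sqcup\partial A(J,t)$, whose invariant is $s(\partial\Sigma)-2$.
\end{proof}

Define
\[ \theta_p(J)=\inf\{\,t : A(J,t) \text{ is extremal in characteristic } p\,\}. \]
This is a variant of the thresholds for doubled knots studied in~\cite{ln,lz}. Only upper bounds for it will be needed. By Lemma~\ref{tie}, $A(J,t)$ is extremal for all $t\ge\theta_p(J)$, and upper bounds add:
\begin{equation}\label{add}
\theta_p(J)\le t \ \text{ and }\ \theta_p(J')\le t' \quad\Longrightarrow\quad \theta_p(J\,\#\,J')\le t+t'.
\end{equation}

\section{The complex of a full twist.}

Let $F$ be the full right-handed twist on $2m$ strands, with $m$ strands oriented each way, and let $I$ be the identity tangle. The first lemma is a local form of an argument from~\cite{mmsw}.

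\begin{lemma}\label{eps}
There is a chain map $\varepsilon\colon[F]\to[I]$, preserving both degrees, that takes pure classes to pure classes in a diagram containing $F$. Hence a right twist of an extremal surface is extremal.
\end{lemma}

\begin{proof}
Let $T$ be the closure of $F$. A sequence of $2m$ band moves turns $F$ into $I\sqcup T$. By~\cite[Theorem 1.1]{re}, $s(T)=1-2m$ over every field. Thus $T$ has a pure class $y$ of degree $-2m$ that is not divisible by $H$ modulo torsion. Since $R$ is a principal ideal domain, there is a chain map $\phi\colon C(T)\to R$ of quantum degree $2m$ with $\phi(y)=1$. Let $\varepsilon$ be the map of the band moves followed by $1\otimes\phi$, and apply (c) and (d).
\end{proof}

The next lemma is essentially due to Rozansky~\cite{ro}. A proof is included for completeness.

\begin{lemma}\label{ft}
For $k\ge1$, the complex $[F^k]$ is homotopy equivalent to a complex of flat tangles without closed loops, in which a tangle with $r$ through strands appears only in homological degrees at most $-kr^2/2$.
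\end{lemma}

\begin{proof}
For even $N$, let $F_N$ be the full twist on $N$ strands, all oriented upward. We claim that $[F_N]$ is equivalent to a complex in which tangles with $r$ through strands lie in degrees at most $(N^2-r^2)/2$. This is clear for $N=0$; proceed by induction.

The complex $[F_N^{-1}]$ has the identity tangle in degree $0$. Its other terms have negative degree and fewer than $N$ through strands. Let $Z$ be the complex of these other terms, shifted up by one, so that it lies in degrees at most $0$. Since $[F_N][F_N^{-1}]\simeq[I]$, rotating a mapping cone shows that $[F_N]$ is equivalent to a complex built from $[I]$, in degree $0$, and $[F_N]Z$.

After closed loops are removed, each term of $Z$ is a product $\mu\nu$, where $\mu$ consists of cups and $r<N$ through strands and $\nu$ consists of caps and $r$ through strands. The tangle $F_N\mu\nu$ is isotopic to $\mu F_r\nu$. With the through strands oriented upward, the first diagram has $(N^2-r^2)/2$ negative crossings and the second has none. So $[F_N]\mu\nu$ is equivalent to $\mu[F_r]\nu$ shifted up by $(N^2-r^2)/2$. The claim follows from the inductive hypothesis for $F_r$.

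Reversing half the strands of $F_N$ creates $N^2/2$ negative crossings, which gives the lemma for $k=1$. A product of $k$ flat tangles can have $r$ through strands only if each factor has at least $r$, and the general case follows.
\end{proof}

Let $P$ be such a complex for $F^2$. It vanishes in positive degrees, and the tangles in $P^0$, $P^{-1}$, $P^{-2}$ have no through strands. Applying Lemma~\ref{eps} twice gives a map $P\to[I]$, again denoted $\varepsilon$. Let $x_\ell^+$ and $x_\ell^-$ be the operators at the top and bottom ends of the $\ell$th strand. They commute with all maps of tangle complexes, and on $[I]$ both are written $x_\ell$. By (a), there are homotopies $h_\ell$ on $P$ with $dh_\ell+h_\ell d=x_\ell^+-x_\ell^-$.

\begin{lemma}\label{phi}
Modulo $H$, there is a map $\Phi\colon P\to[I]$ of bidegree $(1,0)$ such that $\Phi d=0$ and $\Phi h_\ell=x_\ell\varepsilon$ for all $\ell$.
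\end{lemma}

\begin{proof}
A flat tangle with no loops and no through strands is a pair of crossingless matchings, one at the top and one at the bottom. By neck cutting, the space of morphisms between two such tangles is the tensor product of the spaces for the top and the bottom matchings. Composition respects this splitting.

A matching $\mu$ joins odd-numbered points to even-numbered points, so it defines a permutation of $m$ letters. Let $\pi(\mu)\in\{0,1\}$ be its parity. The circles obtained by gluing $\mu$ to $\mu'$ correspond to the cycles of the quotient of the two permutations. A basis morphism $\mu\to\mu'$ has degree equal to the number of these circles, minus $m$, minus twice the number of dots. This degree is therefore congruent to $\pi(\mu')-\pi(\mu)$ modulo $2$.

For a morphism $f=f^+\otimes f^-$ whose top part $f^+\colon\mu\to\mu'$ is homogeneous, set
\[ f'=\frac{\pi(\mu')-\pi(\mu)-\deg f^+}{2}\; f , \]
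and extend linearly. The coefficient is an integer and is additive under composition, so $f\mapsto f'$ is a derivation in every characteristic. Also $(x_\ell^+)'=x_\ell^+$ and $(x_\ell^-)'=0$.

Define $\Phi=\varepsilon d'$ on $P^{-1}$, and $\Phi=0$ elsewhere. Recall that $\varepsilon d=0$. On $P^{-2}$ we have $d'd+dd'=0$, so $\Phi d=0$. On $P^0$ we have $dh_\ell=x_\ell^+-x_\ell^-$, so $d'h_\ell+dh_\ell'=x_\ell^+$. Applying $\varepsilon$ gives $\Phi h_\ell=x_\ell\varepsilon$.
\end{proof}

The derivation used here is the grading derivation of Khovanov's arc ring. It is an infinitesimal version of the twisting by the grading that appears in~\cite{bpw}.

\section{Adding a left twist to a band.}

Let $\Sigma$ be a disk with bands $\beta_1,\dots,\beta_r$, and put $\chi=1-r$. Choose a diagram $D$ of $\partial\Sigma$ and mark on each band a short flat piece that is free of crossings. Cutting every band at its mark gives a diagram $D^\circ$ of the unknot. Let $u_i$ and $v_i$ be points on the two cut ends of $\beta_i$. The band move that restores $\beta_i$ induces a map $S_i$ with $S_ix_{u_i}=S_ix_{v_i}$. Put $S=S_1\cdots S_r$. Let $\gamma_i$ be the loop formed by the core of $\beta_i$ and an arc in the disk, oriented to run from $v_i$ to $u_i$ in the cut surface.

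The homology of $D^\circ$ is $V$, in homological degree $0$. Choose a cycle $e$ representing $1\in V$, and homogeneous chains $y_i$ with $dy_i=(x_{u_i}-x_{v_i})e$. Then $Sy_i$ is a cycle. Define
\[ \alpha=[Se]\in\calh^{0,\chi}(\partial\Sigma),\qquad \eta_i=[Sy_i]\in\calh^{-1,\chi-2}(\partial\Sigma). \]
Since $\calh^{-1}(D^\circ)=0$, the class $\eta_i$ does not depend on the choice of $y_i$. Changing $e$ by a boundary also has no effect. The class $x_z\alpha$ is pure, of degree $\chi-2$. If $\Sigma$ is extremal, then by (c) this class is not divisible by $H$, so it is nonzero in Khovanov homology.

\begin{proposition}\label{functional}
Suppose that $\Sigma$ is obtained from an extremal surface $\widetilde\Sigma$ by two right twists along $O$, and that these appear in $D$ as a box containing $F^2$, away from the marks. Then there is an $\ff$-linear functional on $\calh^{-1,\chi-2}(\partial\Sigma)$ taking each $\eta_i$ to $\lk(\gamma_i,O)\in\ff$.
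\end{proposition}

\begin{proof}
Replace the complex of the box by $P$, in both $D$ and $D^\circ$. This is compatible with $S$ and with the operators $x_z$ outside the box, so it does not affect the $\eta_i$. Tildes will denote objects associated with $\widetilde\Sigma$. Since $x_ze$ is pure, Lemma~\ref{eps} shows that $\varepsilon[e]=\lambda[\tilde e]$ for some nonzero $\lambda\in\ff$.

Now work modulo $H$. Extend $\Phi$ by the identity outside the box, with the usual signs. It commutes with $S$, and it anticommutes with $d$ and with the local homotopies at crossings outside the box.

Take a path along $D^\circ$ from $v_i$ to $u_i$. Let $h$ be its homotopy, using $h_\ell$ for an upward passage along the $\ell$th strand of the box and $-h_\ell$ for a downward passage. We may take $y_i=he$. Let $\tilde h$ be the homotopy of the same path in $\widetilde D^\circ$. By Lemma~\ref{phi},
\[ \Phi h+\tilde h\Phi=\sum\pm x_\ell\varepsilon , \]
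with one term for each passage. The path closes up to a loop homologous in $\Sigma$ to $\gamma_i$. So, with $O$ suitably oriented, the signs add up to $\lk(\gamma_i,O)$.

The cycle $\Phi e$ has homological degree one in the complex of an unknot, so $\Phi e=dw$ for some $w$. Then
\[ S\tilde h\Phi e=S(x_{u_i}-x_{v_i})w-dS\tilde hw=-dS\tilde hw \]
is a boundary. All the $x_\ell$ act in the same way on the homology of the unknot. Hence, in the Khovanov homology of $\partial\widetilde\Sigma$,
\[ \Phi\eta_i=\lk(\gamma_i,O)\,\lambda\, x_z\tilde\alpha . \]
Since $\widetilde\Sigma$ is extremal, $\lambda x_z\tilde\alpha\ne0$. Compose $\Phi$ with a functional taking this class to $1$.
\end{proof}

Let $\Sigma^+$ be obtained from $\Sigma$ by adding a left twist to $\beta_r$ at its mark. Let $\Sigma_0$, with diagram $D_0$, be obtained by cutting $\beta_r$ there. The two new crossings of $\Sigma^+$ are positive. The usual simplification of the complex of two crossings shows that $C(\partial\Sigma^+)$ is homotopy equivalent to the total complex of
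\begin{equation}\label{triangle}
C(D_0)\{1\}\xrightarrow{\ x_{u_r}-x_{v_r}\ }C(D_0)\{3\}\xrightarrow{\ S_r\ }C(D)\{4\}.
\end{equation}
Here braces denote quantum shifts, and the three terms are shifted up in homological degree by $0$, $1$, $2$. The equivalence commutes with the $x_z$ for $z$ outside the twist.

Call a marked diagram {\it simple} if $\calh^{0,\chi}$ is spanned by $\alpha$ and $\calh^{-1,\chi-2}$ is spanned by the $\eta_i$. Every diagram of the boundary of a disk is simple.

\begin{proposition}\label{band}
If $D_0$ is simple and $\eta_r$ is not in the span of $\eta_1,\dots,\eta_{r-1}$, then $\Sigma^+$ is extremal.
\end{proposition}

\begin{proof}
Suppose that $\Sigma^+$ is not extremal. All quantum degrees in its complex have the parity of $\chi$, so there is a cycle $y$ of bidegree $(0,\chi)$ representing a pure class. By (e), $(y-\bar y)/H$ is a cycle of bidegree $(0,\chi+2)$ with nonzero projection to the principal line. Write its image in~\eqref{triangle} as $(z_0,z_1,z_2)$. With a suitable choice of signs,
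\[ dz_0=0,\qquad dz_1=(x_{u_r}-x_{v_r})z_0,\qquad dz_2=S_rz_1 . \]

Invert $H$ and apply the idempotent $\prod x_z/H$, for a set of points outside the twist meeting all components of $D$ and $D_0$. By (d), the subcomplex formed by the last two terms of~\eqref{triangle} becomes acyclic. Therefore $[z_0]$ is nonzero in $\calh^{0,\chi+1}(D_0)$.

Put $S'=S_1\cdots S_{r-1}$. Since $D_0$ is simple, we may rescale $(z_0,z_1,z_2)$ and add a boundary so that $z_0=S'e$. Then $S'y_r-z_1$ is a cycle of bidegree $(-1,\chi-1)$ in $C(D_0)$. It is thus homologous to a linear combination of the $S'y_i$ with $i<r$. Apply $S_r$. Since $S_rz_1$ is a boundary, $\eta_r$ is a linear combination of $\eta_1,\dots,\eta_{r-1}$, a contradiction.
\end{proof}

\begin{lemma}\label{simple}
Let $M\ge0$, and suppose that $\calh^i(\partial A(J,t))=0$ for all $i>M$. If $f\ge M/2+1$, then every marked diagram of $\partial A(J,t+f)$ is simple.
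\end{lemma}

\begin{proof}
Write $L_f=\partial A(J,t+f)$. Apply~\eqref{triangle} with $\Sigma=A(J,t+f)$, so that $\partial\Sigma^+=L_{f-1}$ and $D_0=D^\circ$. Let $Q$ be the quotient complex formed by the first two terms. Its homology consists of a copy of $V$ in each of the degrees $0$ and $1$. The elements of top quantum degree in these copies are the multiples of $(e,y_1)$ and $(0,e)$, respectively. There are exact sequences
\[ H^{i+1}(Q)\longrightarrow\calh^i(L_f)\longrightarrow\calh^{i+2}(L_{f-1}), \]
in which these two generators map to $\pm\eta_1$ and $\pm\alpha$.

Taking $i\ge1$ shows by induction that $\calh^i(L_f)=0$ for $i>\max(M-2f,0)$. If $f\ge M/2+1$, then $\calh^1(L_{f-1})=\calh^2(L_{f-1})=0$. The first map is then onto for $i=-1$ and $i=0$, which proves the lemma.
\end{proof}

\section{Knots that detect the characteristic.}

Fix $n\ge1$. The notation $p\mid n$ will mean that $p$ is a prime dividing $n$; in particular, $0\nmid n$.

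Plumb together two unknotted, untwisted annuli with cores $a$ and $b$. Let $O_a$ and $O_b$ be small circles linking the two bands of the resulting genus one surface. Let $\gamma_2=b$, and let $\gamma_1$ be the image of $a$ under $n$ Dehn twists about $b$. These two curves meet once. Hence the surface shrinks within itself to a neighborhood of $\gamma_1\cup\gamma_2$, which is a disk with two bands $\beta_1$ and $\beta_2$.

The band $\beta_1$ passes once through $O_a$, and $n$ times in the same direction through $O_b$. The band $\beta_2$ passes once through $O_b$ and not through $O_a$. The curve $a$ can be taken to run once over $\beta_1$, and $n$ times in the same direction over $\beta_2$.

For $k,f,j\ge0$, define $\Sigma(k,f,j)$ by performing $k$ right twists along $O_b$, performing $f$ right twists along $O_a$, and adding $j$ left twists to $\beta_2$. These operations take place in disjoint balls, and we use a marked diagram that displays all of them. The surface $\Sigma(k,f,0)$ is a plumbing of $A(U,f)$ and $A(U,k)$.

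\begin{lemma}\label{family}
There is an integer $f_0\ge1$, depending only on $n$, such that $\Sigma(k,f,j)$ is extremal in characteristic $p$ whenever $k\ge2j+1$ and one of the following holds:
\[ \text{\rm (i) } p\mid n \text{ and } f\ge f_0; \qquad\qquad \text{\rm (ii) } f\ge f_0+2j. \]
\end{lemma}

\begin{proof}
Cutting $\beta_2$ leaves an annulus with core $\gamma_1$, whose isotopy class does not depend on $j$. When $f=0$, its boundary has a diagram consisting of $F^k$, on $2n$ strands, and a fixed tangle with some number $M$ of crossings. By Lemma~\ref{ft}, its homology vanishes above degree $M$ for every $k$. A twist along $O_a$ just raises the framing of this annulus by one. Choose $f_0\ge M/2+1$. By Lemma~\ref{simple}, the diagram obtained by cutting $\beta_2$ is simple whenever $f\ge f_0$.

Now use induction on $j$. The surface $\Sigma(1,1,0)$ is bounded by the left-handed trefoil, so it is extremal. By Lemma~\ref{eps}, so is $\Sigma(k,f,0)$ for all $k,f\ge1$.

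Suppose that the hypotheses hold for $(k,f,j+1)$, and consider the classes $\eta_1,\eta_2$ of $\Sigma(k,f,j)$. By induction, $\Sigma(k-2,f,j)$ is extremal. Proposition~\ref{functional}, applied to $O_b$, gives a functional with
\[ \eta_1\mapsto\pm n,\qquad \eta_2\mapsto\pm1 . \]
In case (i) we have $n=0$ in $\ff$, so $\eta_2$ is not a multiple of $\eta_1$. In case (ii) the surface $\Sigma(k,f-2,j)$ is also extremal, and $O_a$ gives a second functional with
\[ \eta_1\mapsto\pm1,\qquad\eta_2\mapsto0 . \]
The two functionals show that $\eta_1$ and $\eta_2$ are independent. In either case, Proposition~\ref{band} shows that $\Sigma(k,f,j+1)$ is extremal.
\end{proof}

On $\Sigma(k,f,0)$ the curve $a$ is an unknot with framing $f$. The twists in $\beta_2$ are left twists along a circle having linking number $\pm n$ with $a$. So on $\Sigma(k,f,j)$ the curve $a$ has framing $f-n^2j$. Its knot type does not depend on $f$, because it passes only once through $O_a$. Let $J_{n,j}$ be the mirror image of this knot for $k=2j+1$.

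\begin{proposition}\label{detect}
Let $j>0$ be even, and put $J=J_{n,j}$ and $N=n^2j$. Then:
\begin{enumerate}
\item[(A)] $\theta_p(J)\le N$ and $\theta_p(-J)\le-N+2j+f_0$ for every $p$;
\item[(B)] $\theta_p(-J)\le-N+f_0$ if $p\mid n$;
\item[(C)] $\theta_p(J)\le N-j/2$ if $p\nmid n$;
\item[(D)] $2\tau(J)\le N-nj$.
\end{enumerate}
\end{proposition}

\begin{proof}
The surface $\Sigma(2j+1,f,j)$ is obtained by adding one band to a neighborhood of $a$, and that neighborhood is $A(-J,f-N)$. Lemma~\ref{family}, with $f=f_0$ and with $f=f_0+2j$, gives both bounds on $\theta_p(-J)$.

The knot $J$ is obtained from an unknot by $j$ right twists along a circle $O$ with linking number $\pm n$. These twists turn $A(U,0)$ into $A(J,N)$, so $\theta_p(J)\le N$ by Lemma~\ref{eps}.

Suppose that $p\nmid n$. If two right twists along $O$ are applied to an extremal annulus, then the resulting annulus has $\eta_1\ne0$, by Proposition~\ref{functional}. By Proposition~\ref{band}, lowering its framing by one gives an extremal annulus. Repeating this $j/2$ times, starting from $A(U,0)$, proves (C).

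Finally, $J$ bounds a disk $B$ in a punctured connected sum of $j$ copies of $\overline{{\bf CP}}{}^2$, representing the class $(n,\dots,n)$. In a negative definite 4-manifold with $b_1=0$ and boundary $S^3$, such a disk satisfies $2\tau(J)+|[B]|+[B]\cdot[B]\le0$, where $|\cdot|$ is the $L^1$ norm in a diagonal basis~\cite[Theorem 1.1]{os}. This is (D).
\end{proof}

\section{Alexander polynomial one knots with prescribed $\tau$ and $s_p$.}

Let $T_r$ be the $(r,r+1)$-torus knot. For every $p$,
\begin{equation}\label{torus}
\theta_p(T_r)\le r^2,\qquad \theta_p(-T_r)\le-(r^2-r-1),\qquad 2\tau(T_r)=r^2-r .
\end{equation}
The first bound follows from Lemma~\ref{eps}, since $T_r$ is obtained from an unknot by one right twist with linking number $r$. For the second, $T_r$ has a Legendrian representative with Thurston-Bennequin number $t=r^2-r-1$. By Livingston and Naik~\cite[Theorem 2]{ln}, its $t$-twisted positive double $D_+(T_r,t)$ has $s_p=2$. (Their theorem applies to any integer-valued concordance homomorphism that bounds the 4-genus and is sharp on positive torus knots.) The mirror image of the double therefore bounds an extremal genus one surface, and cutting the clasp band leaves $A(-T_r,-t)$.

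Call a function $c$ on $\{\tau\}\cup\calp$ {\it admissible} if $c(p)=c(0)$ for all but finitely many $p$. Integer multiples of knots denote connected sums.

\begin{lemma}\label{signs}
For every admissible function $\sigma$ with values in $\{\pm1\}$, there is a knot $Y$ with $\sigma(\tau)\tau(Y)>0$ and $\theta_p(-\sigma(p)Y)\le-1$ for all $p$.
\end{lemma}

\begin{proof}
By taking mirror images, we may assume that $\sigma(0)=-1$.

We first arrange the conditions on $\theta_p$. Let $n$ be the product of the primes $p$ with $\sigma(p)=1$. Choose $j>4f_0$ divisible by $4$, put $N=n^2j$, and let
\[ W=r^2J_{n,j}\ \#\ -(N-j/4)\,T_r . \]
By \eqref{add}, \eqref{torus}, (B) and (C),
\begin{align*}
\theta_p(-W)&\le r^2(f_0-j/4) &&\text{if } p\mid n,\\
\theta_p(W)&\le-r^2j/4+(N-j/4)(r+1) &&\text{if } p\nmid n.
\end{align*}
For large $r$ both bounds are negative. Thus $\theta_p(-\sigma(p)W)\le-1$ for all $p$.

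To correct $\tau$, choose the parameters afresh. Let $n=12|\tau(W)|+7$, take an even $j\ge f_0$ for this $n$, and put $N=n^2j$. Take $r$ so large that $N(r+1)\le r^2j$, and let
\[ E=r^2J_{n,j}\ \#\ -N\,T_r,\qquad m=3r^2j . \]
By \eqref{add}, \eqref{torus} and (A), for every $p$,
\[ \theta_p(E)\le N(r+1)\le m,\qquad \theta_p(-E)\le r^2(2j+f_0)\le m . \]
By (D), $2\tau(E)\le-nr^2j+Nr\le-(n-1)m/3$. Hence
\[ \tau(E)\le-(2|\tau(W)|+1)m<-(m+1)|\tau(W)| . \]
The knot $Y=(m+1)W\ \#\ -\sigma(\tau)E$ has the required properties.
\end{proof}

\begin{proposition}\label{genusone}
For every admissible function $c$ with values in $\{-1,0,1\}$, there is a knot $K$ of genus at most one with Alexander polynomial one, $\tau(K)=c(\tau)$, and $s_p(K)=2c(p)$ for all $p$.
\end{proposition}

\begin{proof}
Write $2c=\sigma_1+\sigma_2$, where $\sigma_1=1$ exactly when $c\ge0$, and $\sigma_2=1$ exactly when $c>0$. Both $\sigma_i$ are admissible functions with values in $\{\pm1\}$. Let $Y_1$ and $Y_2$ be the knots given by Lemma~\ref{signs}, and let $K$ be the boundary of the plumbing of $A(Y_1,0)$ and $A(Y_2,0)$. Its Seifert matrix is
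\[ \left(\begin{array}{cc} 0&1\\0&0\end{array}\right), \]
so its Alexander polynomial is trivial. By Levine~\cite[Theorem 1.1]{le}, $\tau(K)$ is $1$ if both $\tau(Y_i)$ are positive, $-1$ if both are negative, and $0$ otherwise. Thus $\tau(K)=c(\tau)$.

Suppose that $c(p)=-1$. Then both $A(Y_i,-1)$ are extremal. The surface for $K$ is obtained from the plumbing of two copies of $A(U,1)$, which is bounded by the left-handed trefoil, by tying the $Y_i$ into the bands with framing $-1$. By Lemma~\ref{tie}, $s_p(K)\le-2$, and the genus bound gives equality. If $c(p)=1$, the same argument applies to $-K$.

Suppose that $c(p)=0$. Then $A(Y_2,0)$ is extremal, and its boundary is one band move from $K$, so $s_p(K)\le0$. Likewise $A(-Y_1,0)$ is extremal, so $s_p(-K)\le0$. Hence $s_p(K)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The inequalities are necessary by the genus bounds. For a fixed knot, $s_p$ is determined by the ranks in characteristic $p$ of finitely many integer matrices, so $s_p=s_0$ for all but finitely many $p$.

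Conversely, regard the given integers as an admissible function $c$, and let $g_0=\max|c|$. For $1\le i\le g_0$, let $c^{(i)}$ be the sign of $c$ where $|c|\ge i$, and $0$ elsewhere. These functions are admissible and not identically zero, and their sum is $c$. Proposition~\ref{genusone} realizes each of them by a polynomial one knot, which is nontrivial and so has genus one. Take the connected sum of these $g_0$ knots and $g-g_0$ copies of an untwisted double of a nontrivial smoothly slice knot. This double is smoothly slice and has genus one and polynomial one. Since genus, $\tau$ and the $s_p$ are additive, the sum has the required invariants.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Linear independence and the existence of the $K_p$ follow from Theorem~\ref{main}. The homomorphism
\[ \Big(\frac{s_p-s_0}{2}\Big)_{p\text{ prime}}\colon\ \calc\longrightarrow\bigoplus_{p\text{ prime}}\zz \]
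takes the $K_p$ to the standard basis, so they form a basis of a summand. By Sato~\cite{sa}, a genus one knot is $\nu^+$-equivalent to the unknot or to one of the two trefoils, and $\tau$ distinguishes these cases. Thus each $K_p$ is $\nu^+$-equivalent to the unknot, and this property is preserved by sums and inverses.
\end{proof}

The invariant $\delta$ is independent of all those in Corollary~\ref{cor}. Indeed, $\tau$ and every $s_p$ vanish on the polynomial one knot $D_+(T_{2,5},0)\,\#-D_+(T_{2,3},0)$ by~\cite{ln}, while $\delta$ does not~\cite{mo}.

\end{document}
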